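# Asymptotic Velocities, Clusters and Modified Scattering for Large Solutions of the Gravitational Vlasov–Poisson System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional gravitational Vlasov–Poisson system as $t\to\infty$, with no assumption on the size, symmetry or energy of the compactly supported initial data. We prove that the rescaled mass density $t^3\rho(t,tq)$ of every solution converges, together with its second moment, to a measure $\mu$, and that the rescaled field converges to the field generated by $\mu$. The solution splits into countably many clusters of sublinear size, one for each atom of $\mu$ and each obeying the virial theorem, and a remainder whose velocity is $x/t$ in the time mean. A dichotomy follows. Either a core of fixed mass and size is present at all large times, or the potential energy decays in the mean like $t^{-2/3}$, up to a logarithm, and almost every star has an asymptotic velocity. If $\mu$ has a density in $L^p$ for some $p>3$, almost every star scatters along a logarithmically corrected straight line. We also prove convergence of the rescaled density for the Schrödinger–Newton equation.

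## 1. Introduction

A galaxy in which close encounters between stars can be neglected is described by a phase-space density $f(t,x,v)\ge0$, where $x,v\in\mathbb R^3$. It evolves according to the gravitational Vlasov–Poisson system

$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\gamma*\rho,\qquad \rho=\int f\,dv,\qquad \gamma(x)=-\frac{x}{|x|^3}. \tag{VP}
$$

Throughout, $f(0)=f_0\in C^1_c(\mathbb R^6)$ is nonnegative, and we rescale so that the total mass is one. The momentum and energy

$$
\mathcal P=\iint vf\,dvdx,\qquad \mathcal H=\frac12\iint|v|^2f\,dvdx-W(t),\qquad W(t):=\frac12\iint\frac{\rho(t,x)\rho(t,x')}{|x-x'|}\,dxdx'
$$

are conserved. The characteristic issuing from $z\in\mathbb R^6$, which we call a star, solves

$$\dot X=V,\qquad \dot V=E(t,X),\qquad (X,V)(0)=z.$$

Statements about almost every star refer to the probability measure $d\sigma=f_0\,dz$.

Solutions are global [14, 19], and their asymptotics are well understood when the data are small [1, 2, 5, 10]. For the relativistic Vlasov–Maxwell system, Pankavich and Ben-Artzi [17] organized the small data theory as a chain of limits. The distribution of velocities converges, its limit gives self-similar profiles in $x/t$ for the density and the field, and the limiting field determines a logarithmic correction to free motion. For large data and *repulsive* forces, the pseudo-conformal identity of Illner–Rein [9] and Perthame [18] forces dispersion. See [16, 21] for further results in that case.

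For large data and *attractive* forces, the terms of this identity have opposite signs, and solutions need not disperse: there are stable steady states [13], and one solution may contain both bound and escaping matter. The closest general results known to us are due to Dolbeault, Sánchez and Soler [7] and Calogero, Calvo, Sánchez and Soler [3]. They compare several notions of dispersion and show that the spatial variance is of order $t^2$ when $\mathcal H>|\mathcal P|^2/2$. This does not decide whether the variance divided by $t^2$ has a limit, or even whether a positive amount of mass escapes.

Much more is known for finitely many bodies. Marchal and Saari [15] proved that in a global Newtonian motion which is not superhyperbolic, each body satisfies $x_i(t)=v_it+O(t^{2/3})$. The existence of asymptotic velocities is also the starting point of $N$-body scattering theory [6, 8]. These arguments depend on $N$ being finite.

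Our goal is to settle the corresponding question for the mass distribution of a continuum of stars: does every solution of (VP) have a self-similar limit in the variable $x/t$? We show that it does, and we then carry out the remaining steps of the scheme of [17].

We write $A\lesssim B$ if $A\le CB$ for $t\ge1$, where $C$ depends on $f_0$ and on parameters declared to be fixed. The open ball of radius $r$ about $v$ is $B_r(v)$. When the limit exists, we set

$$\langle\varphi\rangle=\lim_{T\to\infty}\frac1T\int_1^T\varphi(t)\,dt .$$

### 1.1. Main Results

For $t\geq1$ define

$$
d\mu_t=t^3\rho(t,tq)\,dq,\qquad I(t)=\frac12\int|q|^2d\mu_t,\qquad K(t)=\frac12\iint\Big|v-\frac xt\Big|^2f\,dvdx .
$$

If $0\le g\le f(t)$, then $M[g]$ denotes its mass, and $K[g]$, $W[g]$ are obtained by replacing $f(t)$ with $g$ in $K$ and $W$.

**Theorem 1.1.** *For every solution of (VP) there is a probability measure $\mu$ on $\mathbb R^3$, with mean $\mathcal P$ and $I_\infty:=\frac12\int|q|^2d\mu<\infty$, such that:*

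*(a) $\mu_t\to\mu$ weakly and $I(t)\to I_\infty$ as $t\to\infty$. Moreover,*
$$I(t)\le I_\infty+Ct^{-2/3}\ln^{4/3}(2t). \tag{1.1}$$

*(b) With $E_\infty=\gamma*\mu$, we have $\|t^2E(t,t\,\cdot)-E_\infty\|_{p}\to0$ for $1<p<3/2$.*

*(c) The binding energy $\mathcal B:=I_\infty-\mathcal H$ is nonnegative, and*
$$K(t)-W(t)\to-\mathcal B,\qquad \langle K\rangle=\mathcal B,\qquad\langle W\rangle=2\mathcal B .$$

Write $\mu=\sum_jm_j\delta_{v_j}+\mu_c$, where the $v_j$ are distinct, $m_1\ge m_2\ge\cdots$, and $\mu_c$ has no atoms. If there are only finitely many atoms, the remaining $m_j$ are zero and the corresponding points $v_j$ are omitted everywhere. The next result shows that all of the binding energy is located at the atoms.

**Theorem 1.2.** *There are functions $J(t)\to\infty$ and $\delta(t)\to0$ such that the clusters*
$$f_j(t)=f(t)\,\mathbf 1_{\{|x-tv_j|<t\delta(t)\}},\qquad j\le J(t),$$
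*have disjoint supports. Setting $f_j=0$ for $j>J(t)$ and $f_c=f-\sum_jf_j$, we have:*

*(a) $\sum_j|M[f_j]-m_j|\to0$, and the rescaled density of $f_c$ converges weakly to $\mu_c$.*

*(b) $W-\sum_jW[f_j]\to0$ and $\langle K[f_c]\rangle=0$.*

*(c) Every cluster satisfies the virial theorem $\langle 2K[f_j]-W[f_j]\rangle=0$.*

*(d) $\mathcal B\lesssim\sum_jm_j^{7/3}$.*

The value of $\mathcal B$ separates two types of behavior.

**Theorem 1.3.**

*(a) If $\mathcal B>0$, then $\liminf_{t\to\infty} W(t)\ge\mathcal B$. There are $R,c>0$ such that at every large time some ball of radius $R$ contains mass at least $c$.*

*(b) If $\mathcal B=0$, then*
$$\frac1T\int_1^T(K+W)\,dt\lesssim T^{-2/3}\ln^{4/3}(2T).$$
*The limit $V_\infty=\lim X(t)/t$ exists for almost every star, its law is $\mu$, and*
$$\|X(t)-tV_\infty\|_{L^2(\sigma)}\lesssim t^{2/3}\ln^{2/3}(2t).$$

*Case (b) occurs whenever $\mu$ has no atoms, and whenever $W(t_n)\to0$ along some sequence $t_n\to\infty$.*

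Finally, we describe the stars that scatter. Put $Y(t)=X(t)-tV(t)$ and

$$\mathcal R=\{z:\ |Y(t,z)|=O(t^a)\text{ for some }a<1/3\},\qquad D(t,v)=\int_1^tsE(s,sv)\,ds .$$

Let $f_{\mathcal R}$ be the part of $f$ carried by the stars in $\mathcal R$.

**Theorem 1.4.**

*(a) For almost every star in $\mathcal R$, the limits $V_\infty=\lim V(t)$ and $Y_\infty=\lim\,(Y(t)+D(t,V_\infty))$ exist, and*
$$\frac{X(t)-tV_\infty}{\ln t}\to-E_\infty(V_\infty)\quad\text{in measure on }\mathcal R.$$
*There is $f_\infty\in L^1\cap L^\infty(\mathbb R^6)$ such that*
$$f_{\mathcal R}\big(t,x+tv-D(t,v),v\big)\to f_\infty(x,v)$$
*weakly as measures.*

*(b) If $\mu$ has a density in $L^p$ for some $p>3$, then $\sigma(\mathcal R)=1$, so that (a) applies to $f$ itself. In this case*
$$tW(t)\to\frac12\iint\frac{d\mu(q)\,d\mu(q')}{|q-q'|},\qquad \int_t^\infty K\,ds\lesssim\frac{\ln^2(2t)}t .$$

*Remark 1.5.* By the definition of $\mathcal B$,
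$$\tfrac12\int|q-\mathcal P|^2d\mu=\mathcal H-\tfrac12|\mathcal P|^2+\mathcal B .$$
If $\mathcal H>|\mathcal P|^2/2$, then $\mu$ is not a point mass. Hence there is $c>0$ such that, for large $t$, every ball of radius $ct$ misses mass at least $c$. The growth of the variance found in [7] therefore always comes with the escape of a fixed amount of matter. If $\mathcal H<|\mathcal P|^2/2$, then $\mathcal B>0$ and Theorem 1.2(d) gives $m_1\gtrsim\mathcal B^{3/4}$.

*Remark 1.6.* The exponent $2/3$ is that of [15] and of Kurth's explicit zero-energy solution [11], whose distribution function is unbounded. If $\mathcal B=0$ and $\mu$ has an atom, Theorem 1.3(b) and Chebyshev's inequality give $W(t)\gtrsim t^{-2/3}\ln^{-2/3}(2t)$, so the decay rate is then sharp up to logarithms.

*Remark 1.7.* We do not describe the internal dynamics of the clusters. When $\mathcal B>0$, we do not prove that $X(t)/t$ converges for individual stars outside $\mathcal R$. We prove that $\mathcal R$ accounts for all of $\mu_c$ only under the hypothesis of Theorem 1.4(b).

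### 1.2. Idea of the Proof

In [17], velocities converge because the force along the rays $x=tq$ is $O(t^{-2})$. This fails inside a bound cluster. We show that the same rate, up to a logarithm, holds for the *net* force across suitably chosen moving planes.

Fix a unit vector $e$. The distribution of $e\cdot X/t$ is determined by the quantities
$$\int(e\cdot X-ct)_+\,d\sigma=\max_A\int_A(e\cdot X-ct)\,d\sigma,\qquad c\in\mathbb R .$$
Such a maximum is convex in $t$, up to an error equal to the force on the maximizing set $A$. That error need not be small, because the plane bounding $A$ may cut through a cluster.

We therefore add the term $\frac12\eta t\,\sigma(A)^2$ inside the maximum, with $\eta$ small. It is linear in $t$, so it does not affect convexity in time. It is strictly convex in the mass, so it rewards moving any concentration of matter entirely to one side of the plane. At a maximizer, the slab of half-width $\ell$ about the plane contains mass at most $4\ell/(\eta t)$, *simultaneously for all $\ell>0$*. Each dyadic range of distances then contributes $O(\eta^{-2}t^{-2})$ to the force, and the error is integrable in time.

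The use of a maximum over decompositions to obtain a convex observable insensitive to internal forces is due to Graf [8] for finitely many particles. Our penalization can also be viewed as a sup-convolution in $c$, in the sense of Lasry and Lions [12].

Section 2 contains preliminary estimates, and Section 3 constructs $\mu$. In Section 4 we estimate the kinetic and potential energies. Section 5 treats the limiting field and the logarithmic correction, following the scheme of [17] with estimates averaged over stars in place of uniform ones. The theorems are proved in Section 6, and Section 7 concerns the Schrödinger–Newton equation.

## 2. Preliminary Lemmas

We start from the global existence theorem.

**Theorem 2.1** (Pfaffelmoser [19], Lions–Perthame [14]; see [20]). *For nonnegative $f_0\in C_c^1(\mathbb R^6)$, (VP) has a unique solution $f\in C^1([0,\infty)\times\mathbb R^6)$ whose support is bounded on bounded time intervals. On such intervals $E$ and $\nabla_xE$ are bounded and continuous. The characteristic flow preserves Lebesgue measure, $f$ is constant along it, and $\mathcal P,\mathcal H$ are conserved.*

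We write $q(t)=X(t)/t$ and $u=V-q$. Then $\mu_t$ is the law of $q(t)$, $\dot q=u/t$, and $K=\frac12\int|u|^2d\sigma$. Primes on $q$ and $X$ refer to a second star.

**Lemma 2.2.** *For $0\le g\le f(t)$ and $\rho_g=\int g\,dv$,*
$$\|\rho_g\|_{5/3}^{5/3}\lesssim K[g],\qquad W[g]\lesssim M[g]^{7/6}K[g]^{1/2}. \tag{2.1}$$
*The quantities $\|V\|_{L^2(\sigma)}$, $I$, $K$, $W$ and $\|\rho\|_{5/3}$ are bounded for $t\ge1$.*

*Moreover, let $S\subset\mathbb R^3$ be closed and let $Q$ range over a tiling of $\mathbb R^3$ by closed cubes of side $r$. The pairs with $q,q'\in S$ and $|q-q'|\le r$ contribute to $W(t)$ at most*
$$C\Big(\sum_Q\mu_t(S\cap3Q)^{7/3}\Big)^{1/2}K^{1/2}\lesssim\sup_Q\mu_t(S\cap 3Q)^{2/3}. \tag{2.2}$$

*Proof.* For every $R>0$ we have $\rho_g(x)\lesssim R^3+R^{-2}\int|v-x/t|^2g\,dv$. Optimizing in $R$ gives the first inequality in (2.1). The Hardy–Littlewood–Sobolev and Hölder inequalities give $W[g]\lesssim\|\rho_g\|_{6/5}^2\le\|\rho_g\|_1^{7/6}\|\rho_g\|_{5/3}^{5/6}$, and hence the second.

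The same argument with $|v|$ in place of $|v-x/t|$ yields $W\lesssim\|V\|_{L^2(\sigma)}$. Conservation of energy then bounds $\|V\|_{L^2(\sigma)}$. Thus $\|X\|_{L^2(\sigma)}\lesssim t$, and the other bounds follow.

Finally, each pair in question lies in one of the sets $S\cap3Q$. Apply (2.1) to the part of $f$ with $x/t\in S\cap3Q$, and sum using the Cauchy–Schwarz inequality and the bounded overlap of these sets. ∎

Next we record the virial identity in self-similar variables.

**Lemma 2.3.** *Let $\chi\in C^2(\mathbb R^3)$ have bounded Hessian, and set $N_\chi(t)=t\int\chi\,d\mu_t$. Then*
$$tN_\chi''=\int\nabla^2\chi(q)(u,u)\,d\sigma-\frac12\iint\frac{\omega_\chi(q,q')}{|X-X'|}\,d\sigma d\sigma', \tag{2.3}$$
*where $\omega_\chi(q,q')=|q-q'|^{-2}(\nabla\chi(q)-\nabla\chi(q'))\cdot(q-q')$. In particular $|N''_\chi|\lesssim t^{-1}$ for fixed $\chi$. With $k(t)=\int_1^tK\,ds$ and $c_0=K(1)-W(1)$,*
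$$(tI)'=\mathcal H-K+W,\qquad t(tI)''=2K-W,\qquad tK+k=c_0+tW. \tag{2.4}$$

*Proof.* Since $\dot q=u/t$ and $\dot u=E-u/t$,
$$N_\chi'=\int(\chi(q)+\nabla\chi(q)\cdot u)\,d\sigma,\qquad N_\chi''=\int\big(t^{-1}\nabla^2\chi(q)(u,u)+\nabla\chi(q)\cdot E(t,X)\big)d\sigma .$$
Symmetrizing the last term gives (2.3). The choice $\chi=|q|^2/2$ gives the first two identities in (2.4). Together they imply $(t(K-W))'=-K$, which is the third. ∎

The last identity in (2.4) is the pseudo-conformal law of [9, 18]. We also need two facts about functions of one variable.

**Lemma 2.4.**

*(a) Let $h=\sup_\alpha h_\alpha$ on $[1,\infty)$, where $h_\alpha\in C^2$, the $h_\alpha'$ are uniformly bounded, and the $h_\alpha''$ are uniformly bounded on compact intervals. Let $0\le R\in L^1(1,\infty)$. Suppose that for each $t$ some $\alpha$ satisfies $h_\alpha(t)=h(t)$ and $h_\alpha''(t)\ge-R(t)$. Then $h(t)/t$ has a finite limit $\lambda$, and $h'(t)\le\lambda+\int_t^\infty R$ for almost every $t$.*

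*(b) If $N\in C^2$, $N(t)/t\to\lambda$ and $|N''|\lesssim t^{-1}$, then $N'\to\lambda$ and $\int_1^TtN''dt=o(T)$.*

*Proof.* (a) The function $h$ is Lipschitz and locally semiconvex. Thus $h''$ is a measure with nonnegative singular part, and at almost every point $h$ has a second-order expansion whose second derivative is the density of $h''$. At such a point $h$ is touched from below by $h_\alpha$, so this density is at least $-R$. Hence $h'+\int_1^tR$ is nondecreasing and bounded. Both claims follow.

(b) For $0<\epsilon<1$, Taylor's formula gives $N(t+\epsilon t)-N(t)=\epsilon tN'(t)+O(\epsilon^2t)$. Therefore $\limsup|N'-\lambda|\lesssim\epsilon$. Finally, $tN'-N$ is a primitive of $tN''$ and is $o(t)$. ∎

## 3. Convexity Estimates

Throughout this section $e$ is a unit vector and $y=e\cdot q(t)$.

### 3.1. The Force Across a Plane

Define the maximal function
$$\Lambda(t,\theta)=\sup_{s>0}s^{-1}\sigma(\{|y-\theta|\le s\}).$$
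By the one-dimensional Hardy–Littlewood inequality,
$$|\{\theta:\Lambda(t,\theta)>\lambda\}|\lesssim\lambda^{-1}\qquad(\lambda>0). \tag{3.1}$$

**Lemma 3.1.** *With $\Lambda=\Lambda(t,\theta)$,*
$$\Big|\int_{\{y>\theta\}}E(t,X)\,d\sigma\Big|\lesssim t^{-2}\Lambda^2\ln(2+t/\Lambda).$$

*Proof.* As $\gamma$ is odd, only pairs on opposite sides of the plane $e\cdot x=t\theta$ contribute. Put $\lambda=\Lambda/t$, and consider such pairs with $\ell/2<|X-X'|\le\ell$, where $\ell\in2^{\mathbb Z}$.

Both stars lie within distance $\ell$ of the plane, in a slab of mass at most $\min(1,\lambda\ell)$. Their contribution is therefore $\lesssim\min(\ell^{-2},\lambda^2)$. By Young's inequality it is also
$$\lesssim\ell^{-2}\|\rho\|_{5/3}^2\|\mathbf 1_{B_\ell(0)}\|_{5/4}\lesssim\ell^{2/5}.$$
It remains to sum $\min(\ell^{2/5},\lambda^2,\ell^{-2})$ over $\ell$. If $\lambda\ge1/2$, the sum is $O(1)$. Otherwise, splitting at $\ell=\lambda^5$ and $\ell=\lambda^{-1}$ bounds it by $C\lambda^2\ln(1/\lambda)$. ∎

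### 3.2. Selection of the Plane

Let $0<\eta\le1$, and let $\beta:\mathbb R\to[0,1]$ be Lipschitz with $|\beta'|\le1/(2\eta)$. Constants below do not depend on $\eta$ or $\beta$. Define
$$\Pi(t,c)=\int(y-c)_+\,d\sigma,\qquad \Phi(t,c)=\max_A\Big\{\int_A(y-c)\,d\sigma+\frac\eta2\big(\sigma(A)-\beta(c)\big)^2\Big\},$$
where $A$ ranges over Borel sets of stars.

The maximum is attained. Indeed, the law of $y$ has no atoms, so among sets of mass $m$ the integral $\int_Ay\,d\sigma$ is maximized by an upper level set of $y$. The resulting value is continuous in $(t,m)$, and one then maximizes over $m\in[0,1]$.

Let $m(t,c)$ be the largest mass of a maximizer. This function is upper semicontinuous, hence Borel. Set
$$\theta(t,c)=c-\eta\big(m(t,c)-\beta(c)\big).$$
Since $0\le(\sigma(A)-\beta)^2\le|\sigma(A)-\beta|$, we have
$$\Pi(t,c)\le\Phi(t,c)\le\max_\pm\Big\{\Pi\big(t,c\mp\tfrac\eta2\big)\mp\tfrac\eta2\beta(c)\Big\}\le\Pi(t,c)+\tfrac\eta2. \tag{3.2}$$

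**Lemma 3.2.** *A maximizer of mass $m(t,c)$ equals $\{y>\theta(t,c)\}$ up to a null set. Moreover,*
$$\Lambda(t,\theta(t,c))\le4/\eta,\qquad \theta(t,c_2)-\theta(t,c_1)\ge\tfrac12(c_2-c_1)\quad\text{for }c_1<c_2 .$$

*Proof.* Let $A$ be such a maximizer and $\theta=\theta(t,c)$. Comparing $A$ with $A\cup S$ and with $A\setminus S$ gives
$$\int_S(\theta-y)\,d\sigma\ge\frac\eta2\sigma(S)^2\quad(S\subset A^c),\qquad\int_S(y-\theta)\,d\sigma\ge\frac\eta2\sigma(S)^2\quad(S\subset A).$$
Hence $A^c\cap\{y\ge\theta\}$ and $A\cap\{y\le\theta\}$ are null. If $S$ is either half of the slab $\{|y-\theta|\le s\}$, the same inequalities give $s\,\sigma(S)\ge\frac\eta2\sigma(S)^2$. Thus $\sigma(S)\le2s/\eta$, which proves the bound on $\Lambda$.

Put $\tilde c=c+\eta\beta(c)$, so that $\tilde c_2-\tilde c_1\ge(c_2-c_1)/2$. Up to a term independent of $A$, the maximized expression is
$$\int_Ay\,d\sigma+\tfrac\eta2\sigma(A)^2-\tilde c\,\sigma(A).$$
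Testing the maximizer for each of $c_1,c_2$ in the other problem and adding gives $m(t,c_1)\ge m(t,c_2)$. The last claim follows because $\theta=\tilde c-\eta m$. ∎

**Lemma 3.3.** *The limit $\Ph_\infty(c)=\lim_{t\to\infty}\Phi(t,c)$ exists for each $c$, and*
$$\int_0^\infty\Phi(T,c)\,dc\le\int_0^\infty\Phi_\infty(c)\,dc+\frac1T\int_0^\infty\Phi(1,c)\,dc+\frac{C\ln^2(2T)}{\eta T}. \tag{3.3}$$

*Proof.* Fix $c$. Then $t\Phi(t,c)=\max_Ah_A(t)$, where
$$h_A(t)=\int_A(e\cdot X(t)-ct)\,d\sigma+\frac{\eta t}2(\sigma(A)-\beta(c))^2,\qquad h_A''(t)=\int_Ae\cdot E(t,X)\,d\sigma .$$
The bounds required in Lemma 2.4(a) follow from Theorem 2.1 and Lemma 2.2. By Lemmas 3.1 and 3.2, the maximizer at time $t$ satisfies $h_A''(t)\ge-R(t,c)$, where
$$R(t,c)=Ct^{-2}\Lambda^2\ln(2+t/\Lambda),\qquad\Lambda=\Lambda(t,\theta(t,c))\le4/\eta .$$
This expression is increasing in $\Lambda$, so it is integrable in $t$. Lemma 2.4(a) gives the limit $\Phi_\infty(c)\ge0$ and, after integration in time,
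$$\Phi(T,c)\le\Phi_\infty(c)+\frac{\Phi(1,c)}T+\frac1T\int_1^T\!\!\int_s^\infty R(t,c)\,dt\,ds .$$

By (3.1) and the last assertion of Lemma 3.2, the set of $c$ with $\Lambda(t,\theta(t,c))>\lambda$ has measure $\lesssim\lambda^{-1}$. Summing over the levels $\lambda=2^{2-n}/\eta$, $n\ge0$, yields
$$\int R(t,c)\,dc\lesssim\eta^{-1}t^{-2}\ln(2t),$$
and (3.3) follows. ∎

### 3.3. Convergence of the Rescaled Density

**Lemma 3.4.** *The measures $\mu_t$ converge weakly to a probability measure $\mu$ with finite second moment. Inequality (1.1) holds, and $I(t)\to I_\infty$.*

*Proof.* Take $\beta=0$. By (3.2) and Lemma 3.3, the upper and lower limits of $\Pi(t,c)$ differ by at most $\eta/2$. As $\eta$ is arbitrary, $\int(e\cdot q-c)_+d\mu_t$ converges for all $e$ and $c$.

The second moments of $\mu_t$ are bounded, so the family is tight and these integrals pass to weak limits. Any two limit points therefore have the same one-dimensional marginals. By the Cramér–Wold theorem they coincide, and we call the limit $\mu$.

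To prove (1.1), we choose $\beta$ in terms of $\mu$. Set
$$G(c)=\mu(\{e\cdot q>c\}),\qquad\Pi_\infty(c)=\int_c^\infty G,\qquad\beta(c)=\frac1{2\eta}\int_{c-\eta}^{c+\eta}G .$$
Then $|\beta'|\le1/(2\eta)$ and $G(c+\eta)\le\beta(c)\le G(c-\eta)$. Letting $t\to\infty$ in (3.2) gives
$$\Phi_\infty(c)\le\Pi_\infty(c)+\tfrac\eta2\big(G(c-\eta)-G(c+\eta)\big).$$
The last term has integral $\eta^2$ over $\mathbb R$. The middle bound in (3.2) also gives $\int_0^\infty\Phi(1,c)\,dc\lesssim1$. Since $\Pi\le\Phi$, (3.3) implies
$$\frac12\int(e\cdot q)_+^2\,d\mu_T\le\frac12\int(e\cdot q)_+^2\,d\mu+\eta^2+\frac{C\ln^2(2T)}{\eta T}.$$

Choose $\eta=\min\{1,T^{-1/3}\ln^{2/3}(2T)\}$ and sum over $e=\pm e_1,\pm e_2,\pm e_3$ to obtain (1.1). Lower semicontinuity gives $\liminf I(t)\ge I_\infty$, so $I(t)\to I_\infty$. ∎

Consequently $\mu_t\to\mu$ in the quadratic Wasserstein distance, and $\int\chi\,d\mu_t\to\int\chi\,d\mu$ for every continuous $\chi$ of at most quadratic growth. Lemmas 2.3 and 2.4(b) now show that, for every $\chi\in C^2$ with bounded Hessian,
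$$N_\chi'(t)\to\int\chi\,d\mu,\qquad\int_1^TtN_\chi''\,dt=o(T). \tag{3.4}$$

## 4. Energy Estimates

### 4.1. The Binding Energy

**Lemma 4.1.** *The assertions of Theorem 1.1(c) hold. If $\mathcal B=0$, then*
$$\int_1^T(K+W)\,dt\lesssim T^{1/3}\ln^{4/3}(2T).$$
*In that case $q(t)$ converges almost everywhere to a limit $V_\infty$ with law $\mu$, and*
$$\|q(t)-V_\infty\|_{L^2(\sigma)}\le b(t):=\int_t^\infty\sqrt{2K(s)}\,\frac{ds}s\lesssim t^{-1/3}\ln^{2/3}(2t). \tag{4.1}$$

*Proof.* Apply (3.4) with $\chi=|q|^2/2$. By (2.4), $K-W\to-\mathcal B$ and $\langle2K-W\rangle=0$. Hence $\langle K\rangle=\mathcal B\ge0$ and $\langle W\rangle=2\mathcal B$.

If $\mathcal B=0$, then $\mathcal H=I_\infty$, and (2.4) gives $(tI)'=I_\infty+(k-c_0)/t$. By (1.1),
$$\int_1^T\frac{k(t)}t\,dt=T(I(T)-I_\infty)+O(\ln (2T))\lesssim T^{1/3}\ln^{4/3}(2T).$$
Since $k$ is increasing, $k(T)\ln2\le\int_T^{2T}k\,dt/t$ obeys the same bound. So does $\int_1^TW\,dt$, because $W=K+(k-c_0)/t$.

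Finally, $\|\dot q(s)\|_{L^2(\sigma)}=\sqrt{2K(s)}/s$. The Cauchy–Schwarz inequality on dyadic time intervals gives the bound on $b(t)$. In particular $\dot q$ is integrable in time for almost every star. ∎

### 4.2. Energy Away from the Atoms

Let $J\ge1$ and $\delta>0$. Denote by $W_{J,\delta}(t)$ the contribution to $W(t)$ of the pairs for which $q$ and $q'$ do not lie in a common ball $B_\delta(v_j)$, $j\le J$. Denote by $K_{J,\delta}(t)$ the contribution to $K(t)$ of the stars for which $q$ lies in none of these balls. The constants in the next two lemmas do not depend on $J$ or $\delta$.

**Lemma 4.2.** $\displaystyle\limsup_{t\to\infty}W_{J,\delta}(t)\lesssim m_{J+1}^{2/3}$.

*Proof.* Let $r<\delta/2$. Pairs with $|q-q'|>r$ contribute at most $1/(rt)$. For every other pair counted in $W_{J,\delta}$, both points belong to
$$S=\{q:|q-v_j|\ge\delta/2\text{ for all }j\le J\}.$$
By (2.2), tightness, and weak convergence applied to closed sets,
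$$\limsup_{t\to\infty}W_{J,\delta}(t)\lesssim\sup_Q\mu(S\cap3Q)^{2/3}.$$
As $r\to0$, the upper limit of $\sup_Q\mu(S\cap3Q)$ is at most the mass of the largest atom in $S$, and this is at most $m_{J+1}$. ∎

**Lemma 4.3.** $\displaystyle\limsup_{T\to\infty}\frac1T\int_T^{2T}K_{J,\delta}\,dt\lesssim m_{J+1}^{2/3}$.

*Proof.* We use a convex function that is affine near the first $J$ atoms. Let $\epsilon=\delta/(12J)$. For $e\in\mathbb S^2$, define $\varphi_e$ by $\varphi_e(0)=\varphi_e'(0)=0$ and
$$\varphi_e''(y)=\min\Big\{1,\Big(\epsilon^{-1}\min_{j\le J}|y-e\cdot v_j|-1\Big)_+\Big\},$$
with $\varphi_e''=1$ if there are no atoms. Writing $de$ for normalized surface measure, set
$$\chi(q)=3\int\varphi_e(e\cdot q)\,de,\qquad\text{so that}\qquad\nabla^2\chi(q)=3\int\varphi_e''(e\cdot q)\,e\otimes e\,de .$$
Then $0\le\nabla^2\chi\le\mathrm{Id}$, and $\nabla^2\chi=0$ on each $B_\epsilon(v_j)$, $j\le J$.

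If $|q-v_j|\ge\delta$, the directions with $|e\cdot(q-v_j)|<2\epsilon$ have measure at most $2\epsilon/\delta$. Hence, outside the balls $B_\delta(v_j)$, $j\le J$,
$$\nabla^2\chi\ge(1-6J\epsilon/\delta)\,\mathrm{Id}=\tfrac12\mathrm{Id}.$$
Identity (2.3) therefore gives $K_{J,\delta}\le tN_\chi''+W_{J,\epsilon}$. We conclude by (3.4) and Lemma 4.2. ∎

## 5. Field Limits and Modified Scattering

### 5.1. Convergence of the Field

By scaling, $t^2E(t,tq)=(\gamma*\mu_t)(q)$.

**Lemma 5.1.** *For $1<p<3/2$, both $\gamma*\mu_t-E_\infty$ and $D(t,\cdot)/\ln t-E_\infty$ tend to zero in $L^p(\mathbb R^3)$.*

*Proof.* For these $p$, homogeneity gives $\|\gamma(\cdot-h)-\gamma\|_p\le C_p|h|^{3/p-2}$, and $0<3/p-2<1$. Integrating against an optimal coupling of $\mu_t$ and $\mu$ proves the first claim. The second follows because $D(t,\cdot)=\int_1^t\gamma*\mu_s\,ds/s$. ∎

### 5.2. Modified Scattering

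In the presence of clusters, $\gamma*\mu_t$ is not uniformly bounded. We average it over stars, using conservation of phase-space volume.

**Lemma 5.2.** *The limits $V_\infty$ and $Y_\infty$ of Theorem 1.4(a) exist almost everywhere on $\mathcal R$. On this set, $Y(t)+D(t,V(t))\to Y_\infty$ in measure, and $t(V(t)-V_\infty)$ is bounded in measure.*

*Proof.* Fix $L\ge1$ and $0<a<1/3$, and let
$$A=A(L,a)=\{z:|Y(t)|\le Lt^a\text{ for all }t\ge1\}.$$
Since $\dot q=-Y/t^2$ and $V=q-Y/t$, the limit $V_\infty$ exists on $A$, and
$$|q(t)-V_\infty|+|V(t)-V_\infty|\lesssim t^{a-1}. \tag{5.1}$$

Let $U$ be $q(t)$ or $V(t)$, where $t=\infty$ is allowed. We claim that, for $q_0\in\mathbb R^3$ and $0<r\le1$,
$$\sigma(A\cap\{|U-q_0|\le r\})\lesssim r^3s^{3a},\qquad s=\min\{t,r^{-1/(1-a)}\}. \tag{5.2}$$
If $s=t$, this holds because $z\mapsto(U,Y(t))$ preserves volume. If $s<t$, then (5.1) gives $|V(s)-q_0|\lesssim r$, and we use the volume-preserving map $z\mapsto(V(s),Y(s))$.

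Summing (5.2) over dyadic $r$ gives
$$\sup_{q_0}\int_A|q(t)-q_0|^{-2}d\sigma\lesssim t^{(4a-1)_+}\ln(2t).$$
As $\dot Y=-t^{-1}(\gamma*\mu_t)(q(t))$, Fubini's theorem shows that $\int_1^\infty t^{-a'}|\dot Y|\,dt<\infty$ almost everywhere on $A$, for any $a'>(4a-1)_+$. Thus $|Y(t)|=O(t^{a'})$ there.

Because $\frac13-(4a-1)=4(\frac13-a)$, finitely many repetitions lower the exponent to $1/10$. Up to a null set, $\mathcal R$ is therefore the union of the sets $A(L,1/10)$, $L\in\mathbb N$, and we may assume $a=1/10$.

The right side of (5.2) is now at most $Cr^{8/3}$, so $\int_A|U-q_0|^{-5/2}d\sigma\lesssim1$ uniformly in $q_0$ and $t$. Combine this with (5.1) and the inequality
$$|\gamma(x)-\gamma(x')|\lesssim|x-x'|^{1/2}\big(|x|^{-5/2}+|x'|^{-5/2}\big).$$
For all $s,t\ge1$ and $U\in\{q(t),V(t)\}$ we obtain
$$\int_A|(\gamma*\mu_s)(U)-(\gamma*\mu_s)(V_\infty)|\,d\sigma\lesssim t^{-9/20}. \tag{5.3}$$

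With $s=t$ and $U=q(t)$, this bounds the $L^1(A)$ norm of $\frac d{dt}(Y(t)+D(t,V_\infty))$ by $Ct^{-29/20}$. Hence $Y_\infty$ exists. With $U=V(t)$, integration of (5.3) against $ds/s$ gives
$$\|D(t,V(t))-D(t,V_\infty)\|_{L^1(A)}\lesssim t^{-9/20}\ln t .$$
Finally $\|\dot V\|_{L^1(A)}\lesssim t^{-2}$, which proves the last assertion. ∎

We now show that regularity of $\mu$ alone places almost every star in $\mathcal R$. Let
$$[\nu]^2=\frac12\iint\frac{d\nu(q)\,d\nu(q')}{|q-q'|}.$$
Then $[\,\cdot\,]$ is a Hilbert norm, proportional to the $\dot H^{-1}$ norm, and $tW(t)=[\mu_t]^2$.

**Lemma 5.3.** *If $\mu$ has a density in $L^p$ with $p>3$, the conclusions of Theorem 1.4(b) hold.*

*Proof.* There are no atoms, so Lemma 4.2 gives $W\to0$. Thus $\mathcal B=0$ and (4.1) applies. The potential $|q|^{-1}*\mu$ is bounded and Lipschitz. Convexity of $[\,\cdot\,]^2$ therefore gives
$$[\mu_t]^2\ge[\mu]^2-Cb(t). \tag{5.4}$$

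For an upper bound, take $t$ so large that $b=b(t)\le1$, and set $r=b^{7/13}$. Let $\varsigma$ be the uniform probability density on $B_{r/2}(0)$. By Newton's theorem, the kernel $|q|^{-1}*\varsigma*\varsigma$ is at most $|q|^{-1}$, with equality for $|q|\ge r$. Hence, by (2.2),
$$[\mu_t]^2\le[\varsigma*\mu_t]^2+Ct\Big(\sum_Q\mu_t(3Q)^{7/3}\Big)^{1/2}K^{1/2}.$$
Plancherel's theorem gives $[\varsigma(\cdot-h)-\varsigma]\lesssim|h|r^{-3/2}$. Using the coupling $(q(t),V_\infty)$, we deduce
$$[\varsigma*\mu_t]\le[\mu]+Cbr^{-3/2}.$$
The stars with $|q(t)-V_\infty|>r$ have mass at most $b^2/r^2$. Since $\mu\in L^{7/3}$,
$$\sum_Q\mu_t(3Q)^{7/3}\lesssim\sum_Q\mu(5Q)^{7/3}+(b/r)^{14/3}\lesssim r^4+(b/r)^{14/3}=2b^{28/13}.$$
Altogether,
$$[\mu_t]^2\le[\mu]^2+Cb^{5/26}+Ct\,b^{14/13}K^{1/2}. \tag{5.5}$$

Insert (5.5) into the identity $tK+k=c_0+[\mu_t]^2$. Young's inequality gives
$$tK+k\lesssim1+t\,b^{28/13}.$$
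By the definition of $b$, a bound $b\lesssim t^{-\alpha}$ thus improves to $b\lesssim t^{-\min\{1/2,\,14\alpha/13\}}$. Starting from $\alpha=1/4$, we reach $\alpha=1/2$ in finitely many steps.

It follows that $tK$ and $k$ are bounded, and (5.4)–(5.5) give $[\mu_t]^2\to[\mu]^2$. Then $tK$ converges, and its limit is zero because $K$ is integrable. Hence $k(\infty)=c_0+[\mu]^2$.

Now let $\kappa(t)=\int_t^\infty K\,ds$. By (2.4), (5.4) and the Cauchy–Schwarz inequality,
$$(t\kappa)'=[\mu]^2-[\mu_t]^2\le Cb\le Ct^{-1}(t\kappa)^{1/2}.$$
Thus $t\kappa\lesssim\ln^2(2t)$.

Finally, the Hardy–Littlewood–Sobolev inequality and (2.1) give
$$\int|\dot Y|\,d\sigma=t\int\rho|E|\,dx\lesssim t\|\rho\|_{3/2}^2\le t\|\rho\|_{5/3}^{5/3}\lesssim tK .$$
The bound on $\kappa$ implies $\int_1^\infty t^{9/10}K\,dt<\infty$. Therefore $\int_1^\infty t^{-1/10}|\dot Y|\,dt<\infty$ for almost every star, and $\sigma(\mathcal R)=1$. ∎

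## 6. Proofs of Theorems

*Proof of Theorem 1.1.* The three parts are contained in Lemmas 3.4, 5.1 and 4.1. The mean of $\mu$ is $\mathcal P$ because $\int X(t)\,d\sigma=\int X(0)\,d\sigma+t\mathcal P$. ∎

*Proof of Theorem 1.2.* Choose $\delta_n\downarrow0$ so that the balls $B_{2\delta_n}(v_j)$, $j\le n$, are disjoint and
$$\mu(\partial B_{\delta_n}(v_j))=0,\qquad\mu(B_{\delta_n}(v_j))\le m_j+n^{-2}.$$
Fix $\chi_0\in C_c^\infty(B_2(0))$ equal to $|q|^2/2$ on $B_1(0)$. Set
$$\chi_{j,n}(q)=\delta_n^2\,\chi_0\big((q-v_j)/\delta_n\big),\qquad\epsilon_n=m_{n+1}^{2/3}+1/n .$$
By Lemmas 3.4, 4.2, 4.3 and (3.4), there are powers of two $T_1<T_2<\cdots$ such that, whenever $T_n\le T\le T'\le2T$ and $j\le n$,
$$|\mu_T(B_{\delta_n}(v_j))-m_j|\le2n^{-2},\qquad W_{n,\delta_n}(T)\lesssim\epsilon_n,$$
$$\int_T^{2T}K_{n,\delta_n}\,dt\lesssim\epsilon_nT,\qquad\Big|\int_T^{T'}tN''_{\chi_{j,n}}\,dt\Big|\le\epsilon_nT .$$
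Define $J(t)=n$ and $\delta(t)=\delta_n$ on $[T_n,T_{n+1})$, using $n=1$ also for $t<T_1$.

The first inequality, together with $\delta_n\to0$ and $\mu_t\to\mu$, gives (a). The second and third give (b), after summation over dyadic time intervals.

The Hessians of the $\chi_{j,n}$ are uniformly bounded. They equal the identity on $B_{\delta_n}(v_j)$ and vanish on the other balls. Hence, on $[T_n,T_{n+1})$, identity (2.3) yields
$$\big|2K[f_j]-W[f_j]-tN''_{\chi_{j,n}}\big|\lesssim K_{n,\delta_n}+W_{n,\delta_n}.$$
With the fourth inequality, this proves (c).

By (a), (b), (2.1) and the Cauchy–Schwarz inequality,
$$W\le C\Big(\sum_jm_j^{7/3}\Big)^{1/2}K^{1/2}+o(1).$$
Taking time averages gives $2\mathcal B\le C(\sum_jm_j^{7/3})^{1/2}\mathcal B^{1/2}$, which is (d). ∎

*Proof of Theorem 1.3.* Since $W=K+\mathcal B+o(1)$, we have $\liminf W\ge\mathcal B$. Taking $r=R/t$ and $S=\mathbb R^3$ in (2.2) gives
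$$W(t)\le R^{-1}+C\sup_{x_0}\Big(\int_{B_{3R}(x_0)}\rho(t,x)\,dx\Big)^{2/3}.$$
The choice $R=2/\mathcal B$ proves (a). Part (b) is Lemma 4.1. The final assertion follows from Theorem 1.2(d) and part (a). ∎

*Proof of Theorem 1.4.* The limits exist by Lemma 5.2. The function $f_{\mathcal R}(t,x+tv-D(t,v),v)$ is the density of the image of $\sigma|_{\mathcal R}$ under the map $(Y(t)+D(t,V(t)),V(t))$, and it is bounded by $\|f_0\|_\infty$. By Lemma 5.2, it converges weakly to the image of $\sigma|_{\mathcal R}$ under $(Y_\infty,V_\infty)$. This image therefore has a density $f_\infty\le\|f_0\|_\infty$.

In particular, the law of $V_\infty$ on $\mathcal R$ is absolutely continuous. Lemma 5.1 then gives $D(t,V_\infty)/\ln t\to E_\infty(V_\infty)$ in measure on $\mathcal R$. Part (a) now follows from Lemma 5.2 and the identity
$$X(t)-tV_\infty=-D(t,V_\infty)+\big(Y(t)+D(t,V_\infty)\big)+t\big(V(t)-V_\infty\big).$$
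Part (b) is Lemma 5.3. ∎

## 7. The Schrödinger–Newton Equation

The argument of Section 3 does not depend on having trajectories. We illustrate this with the quantum counterpart of (VP),
$$i\partial_t\psi=-\tfrac12\Delta\psi-(|x|^{-1}*|\psi|^2)\psi .$$
Assume $\psi(0)\in H^1(\mathbb R^3)$, $x\psi(0)\in L^2$ and $\|\psi(0)\|_2=1$. The solution is then global and bounded in $H^1$, and $\|x\psi(t)\|_2\lesssim t$; see [4, Chapter 6].

**Theorem 7.1.** *For every such solution, the probability measures $t^3|\psi(t,tq)|^2dq$ converge weakly as $t\to\infty$.*

*Proof.* Write $\rho=|\psi|^2$ and $E=\gamma*\rho$. Let $p$ be the convolution of $s\mapsto s_+$ with a smooth, even probability density supported in $[-1,1]$. Fix $e$, $c$ and $\eta$, and put
$$L=t^{1/2},\qquad \xi=\frac{e\cdot x-\theta t}L,\qquad\Pi(t,\theta)=\frac Lt\int p(\xi)\rho\,dx,\qquad h_\theta(t)=t\,\Pi(t,\theta)-\frac{t(\theta-c)^2}{2\eta}.$$
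Since $\Pi$ is $1$-Lipschitz in $\theta$, the maximum $h=\max_\theta h_\theta$ is attained in $|\theta-c|\le\eta$, and
$$0\le h(t)/t-\Pi(t,c)\le\eta/2 .$$
At a maximizer,
$$\Pi(t,\theta+s)+\Pi(t,\theta-s)-2\Pi(t,\theta)\le s^2/\eta .$$
The left side is the integral against $\rho$ of the function $(s-|e\cdot x/t-\theta|)_+$, mollified at scale $L/t$. Taking $s=3\ell/t$ gives
$$\int_{|e\cdot x-\theta t|\le\ell}\rho\,dx\le\frac{9\ell}{\eta t}\qquad\text{for all }\ell\ge L. \tag{7.1}$$

The local conservation laws for mass and momentum yield, with $w=\theta+L'\xi$,
$$h_\theta''=\int\frac{p''(\xi)}L\,|(e\cdot\nabla-iw)\psi|^2dx+\int\Big(L''(p-\xi p')-\frac{p^{(4)}}{4L^3}\Big)\rho\,dx+\int p'(\xi)\,e\cdot E\,\rho\,dx .$$
The first term is nonnegative, and the second is $O(t^{-3/2})$. We symmetrize the third, which produces the factor $p'(\xi)-p'(\xi')$, and estimate it at a maximizing $\theta$.

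For pairs at distance greater than $L$, (7.1) and the proof of Lemma 3.1 bound each dyadic contribution by $C\min(t^{-2},\ell^{-2})$. Their total is $O(t^{-2}\ln(2t))$.

Pairs at distance at most $L$ contribute only when both points lie in the slab $\Sigma=\{|\xi|\le2\}$, and $|p'(\xi)-p'(\xi')|\lesssim|x-x'|/L$. By (7.1) and Sobolev's inequality, their total is
$$\lesssim L^{-1}\|\rho\mathbf 1_\Sigma\|_{6/5}^2\le L^{-1}\Big(\int_\Sigma\rho\,dx\Big)^{3/2}\|\rho\|_3^{1/2}\lesssim t^{-5/4}.$$

Lemma 2.4(a), applied to the family $\{h_\theta:|\theta-c|\le\eta\}$, shows that $h(t)/t$ converges. As $\eta$ is arbitrary, $\Pi(t,c)$ converges. It differs from $\int(e\cdot x/t-c)_+\rho\,dx$ by $O(t^{-1/2})$, and we conclude by tightness and the Cramér–Wold theorem, as in Lemma 3.4. ∎
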